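\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sep}{sep}

\title{Acylindrically hyperbolic quotients of $\Out(F_n)$\\ in which Dehn twists have finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

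\begin{document}
\maketitle

\begin{abstract}
Dahmani--Hagen--Sisto used rotating families to show that a mapping class group stays acylindrically hyperbolic when suitable large powers of all Dehn twists are killed. We show that negative curvature also survives the corresponding operation in $\Out(F_n)$. If $n\ge 3$ and $e$ has a large proper odd divisor, then $\Out(F_n)$ modulo the $e$-th powers of all Dehn twists maps onto an acylindrically hyperbolic group. So does the full outer automorphism group of the free Burnside group $B(n,e)$. The proof builds a projection complex from the action on cycles in the Cayley graph of a Burnside group.
\end{abstract}

\section{Introduction}

A basic way to understand the normal closure of a large power in a group is to make that power act as a rotation through a large angle. The rotating families of Dahmani--Guirardel--Osin \cite{DGO} do this in a hyperbolic space, and the spinning families of Clay--Mangahas--Margalit \cite{CMM} do it in a projection complex. Bestvina--Dickmann--Domat--Kwak--Patel--Stark \cite{BDDKPS} showed that the first theory can be deduced from the second. In both, the centers of rotation are independent of each other, and the normal closure is a free product.

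Dehn twists are not independent, since many pairs commute. Dahmani \cite{Da} extended the theory to allow for this, which led to the following result.

\begin{thm}[Dahmani--Hagen--Sisto \cite{DHS}]\label{thm:DHS}
Let $S$ be a surface of finite type and positive complexity. For all nonzero multiples $e$ of a suitable integer, the quotient of the mapping class group of $S$ by the $e$-th powers of all Dehn twists is acylindrically hyperbolic.
\end{thm}

This paper concerns the same question for $\Out(F_n)$. A one-edge splitting of $F_n$ over a cyclic group $\la w\ra$ defines a {\it Dehn twist}, which conjugates one vertex group by $w$ or multiplies the stable letter by $w$. Let $DT_e$ be the normal subgroup generated by the $e$-th powers of all Dehn twists. The twists $x_1\mapsto x_1w$, for $w\in\la x_2,\dots,x_n\ra$, form a free group consisting entirely of Dehn twists. So the free Burnside groups $B(n,e)=F_n/F_n^e$ cannot be avoided here, and the relations between twists are more complicated than commutation. Coulon--Sisto--Wilton \cite[Section 1.3]{CSW} discuss such quotients and the lack of analogs of the tools used for surfaces.

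The known results come from the homomorphism $\Out(F_n)/DT_e\to\Out(B(n,e))$. Bridson--Vogtmann \cite{BV} used the action on $B(n,e)$ to show that quotients of this kind are infinite. For large odd $e$, Coulon \cite{Co} found free subgroups in the image, and Coulon--Hilion \cite{CH} showed that a given exponentially growing automorphism has infinite order there. These statements concern particular elements and subgroups. Our main result gives an action of the whole group.

\begin{thm}\label{thm:main}
Let $n\ge 3$, and let $\phi\in\Out(F_n)$ be atoroidal and fully irreducible. There is $N_0$ such that the following holds whenever $e$ has a proper odd divisor $N\ge N_0$. The group $\Out(B(n,e))$ has a quotient $\Gamma$ acting on a quasi-tree, on which the image of $\phi$ is a loxodromic WPD element. Both $\Gamma$ and the image of $\Out(F_n)$ in $\Gamma$ are acylindrically hyperbolic.
\end{thm}

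The hypothesis holds for all positive multiples of a suitable integer, and for all large odd composite numbers. Acylindrically hyperbolic groups are SQ-universal \cite{DGO} and have many quasimorphisms \cite{BFu}, and polynomially growing automorphisms have finite order in $\Out(B(n,e))$ \cite{CH}. We therefore obtain the following.

\begin{corollary}
For $n$ and $e$ as in Theorem~\ref{thm:main}, the following hold.
\begin{enumerate}[(1)]
\item The group $\Out(F_n)/DT_e$ has an acylindrically hyperbolic quotient in which every polynomially growing element of $\Out(F_n)$ has finite order.
\item Every countable group embeds in a quotient of $\Out(F_n)/DT_e$, and in a quotient of $\Out(B(n,e))$.
\item Both groups have an infinite-dimensional space of homogeneous quasimorphisms.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:main} falls short of an exact analog of Theorem~\ref{thm:DHS}: we do not prove that $\Out(F_n)/DT_e$ itself is acylindrically hyperbolic. The method also says nothing when $e$ is a prime or a power of two.

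We now describe the proof. Choose a prime $q$ with $qN\mid e$, and let $X$ be the Cayley graph of $B=B(n,N)$. Automorphisms of $B(n,e)$ act on the $1$-cycles $z$ of $X$ with coefficients in $\F_q$, and on the classes of finitely supported $1$-cochains $c$. Write $|z|$ and $|c|$ for the sizes of the supports, and $[c,z]$ for the number of translates of $z$ on which $c$ does not vanish. Cycles play the role of currents, cochains that of trees, and $[c,z]$ that of the length pairing. Unlike geodesic words in $B$, these objects transform linearly under automorphisms.

Along the $\phi$-orbit, the size of a cycle or cochain has a coarsely unique minimum and grows exponentially away from it. The central estimate, Proposition~\ref{prop:key}, says that
\[
[c,z]\asymp|\phi^kc|\,|\phi^kz|
\]
when $k$ lies well between the minimum for $c$ and the minimum for $z$. The projection axioms of Bestvina--Bromberg--Fujiwara \cite{BBF} follow from this estimate and a finiteness lemma. The scheme is modeled on the treatment of $\Out(F_n)$ itself by Bestvina--Feighn \cite{BF} and Algom-Kfir \cite{AK}.

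To prove the lower bound on $[c,z]$ we must rule out two kinds of cancellation. Cancellation at short range is controlled by Whitehead graphs of the laminations of $\phi$, used as in Cashen--Macura \cite{CM}. Cancellation at long range is controlled by a unique product theorem for $B$ (Theorem~\ref{thm:far}). That theorem rests on the fact that, as $N\to\infty$, the graph $X$ looks like a tree of circles at every scale. Such spaces were found as asymptotic cones of graded small cancellation groups by Olshanskii--Osin--Sapir \cite{OOS}.

\subsection*{Outline}
Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:burnside} studies the geometry of $X$, and Section~\ref{sec:far} proves the unique product theorem. The central estimate is proved in Section~\ref{sec:key}. In Section~\ref{sec:proj} we verify the projection axioms and prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

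Fix $n\ge3$. Let $F=F_n$ have basis $x_1,\dots,x_n$ and Cayley tree $T$. The integer $N$ is always odd, $B=F/F^N$, and $X=T/F^N$ has path metric $d$. We identify $B$ with the vertex set of $X$. Unless we say otherwise, constants, including those implicit in $O(\cdot)$, do not depend on $N$. We ignore the rounding of lengths to integers.

\subsection{Projection complexes}

Let $\Gamma$ be a group, let $\phi\in\Gamma$ have infinite order, and let $E\le\Gamma$ contain $\la\phi\ra$ with finite index. Give the cosets $Y\in\Gamma/E$ the translates of a word metric on $E$. Suppose that nonempty sets $\pi_Y(Y')\subset Y$ are given equivariantly for $Y\neq Y'$, and put $d_Y(Y',Y'')=\diam(\pi_Y(Y')\cup\pi_Y(Y''))$. The {\it projection axioms} require a constant $\theta$ such that, for distinct cosets,
\begin{enumerate}[(P1)]
\item $\diam\pi_Y(Y')\le\theta$;
\item $d_Y(Y',Y'')>\theta$ implies $d_{Y'}(Y,Y'')\le\theta$;
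\item for fixed $Y',Y''$, only finitely many $Y$ have $d_Y(Y',Y'')>\theta$.
\end{enumerate}

\begin{thm}[{\cite[Theorems A, B and Section 4]{BBF}, \cite[Theorem 1.2]{Os}}]\label{thm:BBF}
If the projection axioms hold, then $\Gamma$ acts on a quasi-tree with $\phi$ loxodromic and WPD. Every subgroup containing $\phi$ is then virtually cyclic or acylindrically hyperbolic.
\end{thm}

\subsection{Free Burnside groups}

We use the graded presentation of $B$ and the terminology of Olshanskii \cite[Chapters 5 and 6]{Ol}. The numbered references below are to that book. The relators are the words $A^N$, where $A$ ranges over a set of cyclically reduced words called {\it periods}. The small parameters of the theory can be taken arbitrarily small once $N$ is large. Thus the terms $o(1)$ below tend to zero uniformly as $N\to\infty$.

A boundary section $p$ of a reduced diagram is {\it smooth} if it is geodesic (Lemma 15.1), or if its label is $A$-periodic for a period $A$ and no cell is $A$-compatible with it (Lemma 19.5). Compatible cells can always be removed by changing the label of $p$ by powers of $A^N$. For large $N$ the group $B$ is infinite, and the following hold.

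\begin{enumerate}[(O1)]
\item Every cell of a reduced disc diagram $\Delta$ has perimeter at most $2|\p\Delta|$ (Corollary 17.1). In particular $X$ has girth at least $N/2$.

\item Let $\Delta$ be a reduced disc diagram with boundary $pt$, where $p$ is smooth. Then $|p|\le(1+o(1))|t|$ (Theorem 17.1). If $\Delta$ has a cell, then it has a cell $\Pi$ with disjoint contiguity subdiagrams to $p$ and $t$, one possibly absent, whose degrees satisfy $\psi_p+\psi_t\ge1-o(1)$ (Corollary 16.1). Their side arcs have length $o(|\p\Pi|)$, we have $\psi_p\le\frac12+o(1)$, and the contiguity arc on $t$ has length at least $(\psi_t-o(1))|\p\Pi|$ (Lemmas 15.3, 15.8, 15.4). If $p$ is $A$-periodic, then $\psi_p=o(1)$ or the contiguity arc on $p$ has length at most $2|A|$ (by the definition of smoothness).

\item Conjugate elements $g,h$ are conjugate by an element of length at most $|g|+|h|$ (Lemma 18.4). Each $g\ne1$ has the form $uA^ju^{-1}$ with $A$ a period, $|A|\le2|g|$ and $|u|\le3|g|$ (Lemmas 18.1, 18.3 and Theorem 17.1). Its centralizer is $u\la A\ra u^{-1}$, which has order $N$ (Theorem 19.5).

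\item There is $\mu_0>0$ with the following property. If $A$ is a period, $1/\mu_0\le m\le N/10$, and $g$ and $A^{-m}gA^m$ both have length at most $\mu_0m|A|$, then $g\in\la A\ra$.
\end{enumerate}
For (O4), note that by (O1) the relation involved holds in rank $|A|-1$. The word $A$ is simple in that rank, so Lemma 18.7 applies.

\subsection{Laminations}

Fix an atoroidal fully irreducible $\phi\in\Out(F)$ and a representative $\Phi\in\Aut(F)$. Let $\Lambda^\pm$ be the attracting lamination of $\phi^{\pm1}$ \cite{BFH}, viewed as an $F$-invariant set of lines in $T$ called {\it leaves}. A {\it $\pm$-word} is the label of a segment of a leaf of $\Lambda^\pm$, read in either direction.

\begin{enumerate}[(L1)]
\item There is $j$ with $|\Phi^j(w)|+|\Phi^{-j}(w)|\ge10|w|$ for all $w\in F$ \cite{BFH,Br}.
\item For every $R$ there is $R'$ such that each $\pm$-word of length $R'$ contains, up to inversion, every $\pm$-word of length at most $R$ \cite{BFH}. There is $K\geq 2$ such that no $\pm$-word contains a $K$-th power.
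\item For $k\ge1$, the word $\Phi^{\pm k}(x_i)$ is a concatenation of $O(k)$ words, each a $\pm$-word or a letter.
\item The boundary of the hyperbolic group $F\rtimes_\Phi\Z$ is a Menger curve \cite{KK}. The Cannon--Thurston map from $\p F$ onto this boundary is continuous and has finite fibers. Two distinct points have the same image exactly when they are joined by a finite chain of leaves \cite{Mi,KL1,KL2}.
\end{enumerate}
In (L2), Perron--Frobenius theory gives $R'=O(R)$. A high power $u^K$ in a leaf would then force all leaves to have period $|u|$, which is impossible; compare \cite{CH}. For (L3), take a train track representative $f$ and a path $\rho$ from the base point to its image. Then $\Phi^k(x_i)$ is $f^k(x_i)$ conjugated by $\rho f(\rho)\cdots f^{k-1}(\rho)$, and every iterate of an edge is a leaf segment.

\section{Burnside groups of large exponent}\label{sec:burnside}

In this section $X_\omega$ denotes an ultralimit of the rescaled graphs $(X,d/r)$ along a sequence with $N\to\infty$ and arbitrary scales $r>0$. It is a complete geodesic space. We omit the index of the sequence.

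\subsection{Rescaled limits}

A {\it relator loop} is a loop in $X$ labeled $A^N$ for a period $A$. By the first assertion of (O2), relator loops are $(1+o(1))$-bi-Lipschitz embedded. A {\it circle} in $X_\omega$ is a limit of relator loops whose lengths are comparable to $r$. Circles are isometrically embedded.

\begin{prop}\label{prop:circles}
Every embedded loop in $X_\omega$ is a circle, and distinct circles share at most one point. In particular, $X_\omega$ contains no embedded theta graph.
\end{prop}

\begin{proof}
If $r$ stays bounded then $X_\omega$ is a tree, so assume $r\to\infty$. Let $P$ be either a circle with two distinct marked points, or a limit of geodesic segments with one marked interior point. The marked points cut $P$ into two parts $P^-$ and $P^+$. We claim:
\begin{quote}
If a path avoiding the marked points joins $P^-$ to $P^+$, then $P$ is a segment and some circle meets both $P^-$ and $P^+$.
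\end{quote}

Work in the approximating graphs, with the marked points at midpoints of edges. For an edge $f$, let $\rho(f)$ be one plus its distance from the marked points, and give $f$ the weight $1+(r/\rho(f))^2$. Let $t$ be an edge path of least weight from $P^-$ to $P^+$. By hypothesis its weight is $O(r)$. If $\rho_0$ is the minimum of $\rho$ on $t$, then $|t|\ge\rho_0/2$, so $t$ has weight at least $r^2/(8\rho_0)$. Hence $\rho_0\ge\delta r$ for a fixed $\delta>0$, and weights are bounded on the $\delta r/2$-neighborhood of $t$. Consequently no subpath of $t$ of length $\ell$ can be replaced by a path of length $o(\ell)$.

Take a reduced diagram with boundary $pt$, where $p$ is smooth and runs along $P$. It has a cell, since $p$ crosses a marked point and $t$ does not. Let $\Pi$ be given by (O2). Its perimeter is $\ell=O(r)$, and its contiguity arc $t_0$ on $t$ has length at least $\ell/4$. If $\psi_p\to0$, then the endpoints of $t_0$ are $o(\ell)$ apart, which is impossible. So $\psi_p$ is bounded away from zero, and the endpoints of the contiguity arc $p_0$ on $p$ are within $o(\ell)$ of those of $t_0$.

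If both endpoints of $p_0$ lay in $P^-$, we could replace the part of $t$ up to the end of $t_0$ by a path of length $o(\ell)$. The same applies to $P^+$. So they lie on different sides, at distance at least $\delta r/2$ from the marked points. If $P$ is a circle, this contradicts $|p_0|\le2|A|=O(r/N)$. If $P$ is a segment, then $\p\Pi$ converges to the required circle. This proves the claim.

The claim implies that an embedded arc with endpoints on a circle lies in that circle. So circles sharing two points coincide. Now let $\lambda$ be an embedded loop, and let $P$ be a limit of geodesics joining two of its points. Each interior point of $P$ is missed by one of the two arcs of $\lambda$. By the claim, it is interior to a subsegment of $P$ contained in a circle. Overlapping subsegments lie in the same circle. So $P$ lies in one circle, and then so does $\lambda$.
\end{proof}

\begin{lemma}\label{lem:margulis}
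There is $\mu\in(0,1)$ such that, for large $N$ and distinct vertices $x,y$, the following hold.
\begin{enumerate}[(1)]
\item If $g\ne1$, then $d(x,y)\le3N\,d(x,gx)+d(y,gy)$.
\item The elements moving both $x$ and $y$ by at most $\mu\,d(x,y)$ lie in one cyclic subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $x=1$. By (O3), we can write $g=uA^ju^{-1}$ and $y=uA^mu'$ with $|m|\le N/2$ and $|u'|\le|g|+d(y,gy)$. This gives (1).

If (2) fails, there is a sequence with $N\to\infty$ and noncommuting elements $g,h$ that move $1$ and $y$ by $o(r)$, where $r=|y|$. Write $g$ and $y$ as above, with $m\ge0$ after inverting $A$ if necessary. Then $|A|,|u|,|u'|$ are $o(r)$ and $m|A|=(1+o(1))r$. The element $h'=u^{-1}hu$ moves $1$ and $A^m$ by $o(r)$. If $m\le N/10$, then $h'\in\la A\ra$ by (O4). Otherwise the relator loop through $1$ and its translate by $h'$ converge to circles with two common points. So the limit of $h'$ preserves this circle and fixes a point of it, and its square fixes the circle pointwise. Applying (O4) with exponent $N/10$ gives $h'^2\in\la A\ra$, and hence $h'\in\la A\ra$ as $N$ is odd. In both cases $g$ and $h$ commute, a contradiction.
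\end{proof}

\subsection{Extreme points}

A finite set in a tree has a point from which all the others are seen in nearly the same direction. The next proposition is a substitute for this fact.

\begin{prop}\label{prop:extreme}
For every $\eta>0$ there are $\eps>0$ and $D$ such that the following holds for large $N$. Let $U$ be a finite nonempty set of vertices and let $r>0$. There are $x\in U$ and a set $P(x)$ of at most $D$ vertices with this property: if a geodesic of length at most $r$ starts within $\eps r$ of $x$ and ends within $\eps r$ of $U$, then every vertex in its first third is within $\eta r$ of $P(x)$.
\end{prop}

\begin{proof}
We descend through the scales. For $z\in U$, call $(z,R)$ {\it good} if there is a set of at most four points $g$, called {\it gates}, with $R\le d(z,g)\le6R$, such that each $y\in U$ with $4R\le d(z,y)\le5R$ satisfies
\[
d(z,g)+d(g,y)\le d(z,y)+R/10
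\]
for some gate $g$. Every pair with $R>\diam U$ is good.

Consider a sequence of good pairs with $N\to\infty$, and pass to the limit at scale $R=1$, based at $z$. Let $U_\omega$ be the limit of $U$. It is closed. The absence of theta graphs gives:
\begin{itemize}
\item[$(*)$] The geodesics from a point $w$ to a given component of $X_\omega\setminus\bar B(w,\rho)$ cross the sphere of radius $\rho$ about $w$ in at most two points.
\end{itemize}
Let $V$ be the union of the components of $X_\omega\setminus\bar B(z,1/2)$ that contain gates. It contains every $y\in U_\omega$ with $4<d(z,y)<5$, and its frontier $\p V$ is finite by $(*)$. Choose a tree $Y$, made of finitely many geodesic segments, that contains $z$ and $\p V$. Put $f=d(\cdot,Y)$.

Apply Ekeland's variational principle to $f$ on the closed set $(U_\omega\cap\bar B(z,4))\setminus V$, starting from $z$, with slope $\kappa=1/20$. We get a point $x$ with $f(x)\ge\kappa\,d(x,z)$ and
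\begin{equation}\label{eq:ekeland}
f(y)\le f(x)+\kappa\,d(x,y)
\end{equation}
for all $y$ in that set. Since $d(x,\p V)\ge\max\{f(x),\frac12-d(x,z)\}\ge\frac1{42}$, inequality \eqref{eq:ekeland} holds for all $y\in U_\omega$ with $d(x,y)<\frac1{42}$. Let $\beta_y$ be a shortest path from such a point $y$ to $Y$. For $w\in\beta_y$ we have $f(y)=d(y,w)+f(w)\ge d(x,y)+f(x)-2d(x,w)$. Thus
\begin{equation}\label{eq:avoid}
d(x,\beta_y)\ge\tfrac{1-\kappa}2\,d(x,y).
\end{equation}
We draw two conclusions.

\medskip
{\it (a) For $a>0$, the union of the first thirds of the geodesics from $x$ to points $y\in U_\omega$ with $a\le d(x,y)<\frac1{42}$ is totally bounded.}

Let $Q$ be the union of $Y$ and a shortest path from $x$ to $Y$. Suppose $p\notin Q$ lies in the first third of $[x,y]$. Take the component of $[x,y]\setminus(Q\cup\beta_y)$ containing $p$, and close it up to a circle by an arc in $Q\cup\beta_y$. If this arc lies in $Q$, it makes up at least half of the circle. If not, then by \eqref{eq:avoid} it has a subarc in $Q$ of length at least $a/8$. Now $Q$ has finite length and distinct circles share no arc. So for each $\delta>0$ only finitely many of these circles are longer than $\delta$, and the others lie within $\delta$ of $Q$. This proves (a).

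\medskip
{\it (b) There are $x'\in U_\omega$, a number $\rho\in(0,\frac12)$, and at most four points at distance $1.2\rho$ from $x'$, such that every geodesic from $x'$ to a point $y\in U_\omega$ with $3.5\rho\le d(x',y)\le6\rho$ contains one of these points.}

If $x$ is isolated in $U_\omega$, this is vacuous for $x'=x$ and small $\rho$. Otherwise we find $x'\in U_\omega$, not a branch point of $Y$, near which \eqref{eq:ekeland} holds with $\kappa=1/5$. If $x$ is not a branch point, take $x'=x$. If it is, choose $y_0\in U_\omega$ at a small distance $\delta>0$ from $x$. On $U_\omega\cap\bar B(y_0,\delta/2)$ we have $f\le3\delta/40$. Ekeland's principle on this set, starting from $y_0$ with slope $1/5$, gives a point $x'$ with $d(x',y_0)\le3\delta/8$, as required.

For small $\rho$, the set $Y\setminus\bar B(x',1.2\rho)$ has at most two components. By \eqref{eq:avoid} for $x'$, each $y$ as in (b) is joined to $Y$ outside this ball. So (b) follows from $(*)$.

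\medskip
By (b), the approximating pairs $(x',\rho R)$ are good for almost every term of the sequence. As the sequence was arbitrary, there is $M$ such that, for large $N$, the existence of a good pair at scale $R$ implies the existence of one at a scale in $[R/M,R/2]$. So for each $r$ there is a good pair with $100r\le R\le100Mr$.

Finally, suppose the proposition fails for some $\eta$, along a sequence with $\eps\to0$ and $D,N\to\infty$. Take such good pairs and pass to the limit. By (a) with $a=\eta r/R$, the approximations of $x$ satisfy the conclusion with a bounded number of vertices. This is a contradiction.
\end{proof}

By removing $x$ from $U$ and repeating, we obtain a linear order on $U$ and sets $P(x)$ for all $x\in U$, such that the conclusion holds for geodesics starting near $x$ and ending near a later point. We call this an {\it $(r,\eta)$-ordering}.

\subsection{Finite subgraphs}

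For a finite graph $Y$, write $|Y|$ for the number of edges and $b_1(Y)$ for the first Betti number. An {\it arc} of $Y$ is a reduced path whose interior vertices have degree two. Cascioli--Shepherd--Tent \cite{CST} showed that every finite subgraph of $X$ has a vertex of degree at most two. We need a quantitative version.

\begin{corollary}\label{cor:sparse}
There is $c_0>0$ such that, for large $N$, every nonempty finite subgraph of $X$ with all degrees at least two has an embedded arc of length at least $c_0N$. Every finite subgraph $Y$ satisfies $b_1(Y)\le|Y|/(c_0N)$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:extreme} to the vertex set, with $r=N/10$ and $\eta=1/24$. In the subgraph, every short reduced path from $x$ extends to one of length $r$, and this is a geodesic by (O1). So there are at most $D$ reduced paths of length $r/4$ from $x$. Each of them contains an arc of length $r/(4D)$. The second statement follows by induction, deleting vertices of degree at most one and long arcs.
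\end{proof}

\begin{lemma}\label{lem:partition}
Let $J,H$ be positive integers with $4H+4\le c_0N$. Every finite set $S$ of edges has a partition $S_0\sqcup S_1\sqcup S_2\sqcup\cdots$ such that $|S_0|\le(2J+2)|S|/H$, while the sets $S_i$ with $i\ge1$ have diameter at most $5H$ and are more than $J$ apart.
\end{lemma}

\begin{proof}
Let $Y$ be the $J$-neighborhood of $S$. By Corollary~\ref{cor:sparse}, we can build $Y$ by successively adding isolated vertices, hanging edges, and arcs of length at least $4H+4$ attached at both ends. When adding an arc, mark one of its edges, at distance more than $H$ from both ends. The unmarked edges form a forest, rooted at the vertices that were added as isolated vertices. Moving a mark by one step changes the difference between the depths of its endpoints by two. So we can choose the marks so that depth modulo $H$ is a $1$-Lipschitz function $f\colon Y\to\Z/H$.

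Choose a residue $a$ for which the set $S_0$ of edges of $S$ having an endpoint with $f$ within $J$ of $a$ has the required size. Partition the rest of $S$ by the components of $Y\setminus f^{-1}(a)$. The parts are more than $J$ apart. The components of the forest minus $f^{-1}(a)$ have diameter less than $2H$. If one of them contains an endpoint of a marked edge, then its vertex of least depth lies on the same side of the same arc. So it contains only one such endpoint. Each component of $Y\setminus f^{-1}(a)$ therefore consists of at most two of these pieces.
\end{proof}

A vertex $v$ of a subgraph $W$ is {\it $R$-plain} if $W\cap\bar B(v,R)$ is a geodesic segment of length $2R$ with midpoint $v$.

\begin{lemma}\label{lem:plain}
Let $W$ be a finite subgraph with all degrees at least two, and let $1\le R\le c_0N/100$. Then all but $O(R|W|/N)$ vertices of $W$ are $R$-plain.
\end{lemma}

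\begin{proof}
Let $Y$ be the union of $W$ with all geodesics of length at most $R+1$ between its vertices, and put $b=b_1(Y)$. Then $Y$ consists of at most $3b$ maximal arcs and closed components without branching. Each of these lies in $W$ or has length at most $R+1$. Hence $c_0Nb\le|Y|\le|W|+3(R+1)b$, and $b=O(|W|/N)$. A vertex of $W$ is $R$-plain unless it lies within $R+1$ of an end of its arc.
\end{proof}

\section{Unique products}\label{sec:far}

Here we show that a translate of an arbitrary finite set rarely meets a union of aperiodic paths in two distant places. Fix $K$ as in (L2), and let $1\le L\le\sqrt N$. A {\it block} is the vertex set of a path in $X$ of length at most $L$ whose label is reduced and contains no $K$-th power. For a finite set $U$, let $\sep_J(U)$ be the largest size of a subset whose points are more than $J$ apart.

\begin{thm}\label{thm:far}
There are constants $C_1,C_2$ such that the following holds for large $N$, with $J=C_1L$. If $W$ is a union of $m$ blocks and $S\subset B$ is finite, then
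\[
\sum_{\gamma\in B}\max\{\sep_J(W\cap\gamma S)-1,\,0\}\le C_2\,m\sqrt L\,(\log N)^2\,|S|.
\]
\end{thm}

The trivial bound is about $mL|S|$. We use the following properties of blocks.

\begin{lemma}\label{lem:blocks}
A word of length $\ell$ can be read along a block from at most $2(1+KL/\ell)$ of its vertices. A block meets each orbit of each cyclic subgroup of $B$ in at most $K$ points.
\end{lemma}

\begin{proof}
Two readings in the same direction with offset at most $\ell/K$ would produce a $K$-th power. For the second statement, consider the labels from the first point of the orbit on the block to the later ones. They commute in $B$, and hence in $F$ by (O1). So they are powers of one word, and they are prefixes of one another. If there are at least two, this word is cyclically reduced, and their exponents have the same sign and absolute value less than $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:far}]
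Put $\eta=\mu/1000$, with $\mu$ from Lemma~\ref{lem:margulis}. We take $C_1$ so large that errors of size $L$ are within all the tolerances below at scales at least $J/2$. The scales $r$ and $\rho$ are powers of two, and two points are {\it at scale $r$} if their distance lies in $(r/2,r]$.

\medskip\noindent{\bf Step 1: nets.}
Let $S^0=S$, and let $S^i$ be a maximal $2^i$-separated subset of $S^{i-1}$. Each $s\in S$ has an {\it approximation} in $S^i$ within distance $2^{i+1}$, which we take to be $s$ when $i=0$. Let $S^i_r$ be the set of points of $S^i$ within $2r$ of another point of $S^i$. If $i=0$ or $2^i\le r/8$, then two points of $S$ at scale $r$ have distinct approximations in $S^i_r$.

If $2^j=8r$, then distinct points of $S^i_r\cap S^j$ have distinct neighbors in $S^i\setminus S^j$. So $|S^i_r|\le2|S^i\setminus S^j|$. Summing, we get
\begin{equation}\label{eq:telescope}
\sum_r|S_r^{i(r)}|\le2(t+3)|S|\qquad\text{if } r\le2^{t+i(r)}\text{ for all }r.
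\end{equation}

\medskip\noindent{\bf Step 2: reduction to one block.}
Choose a base vertex in each block. For each $r>J$, take an $(r,\eta)$-ordering of the base vertices. Call $\gamma$ {\it $r$-active} for a block $\Sigma$ if there are $s,s'\in S$ at scale $r$ such that $\gamma s\in\Sigma$ and $\gamma s'$ lies in a later block.

Points of $W\cap\gamma S$ that are more than $J$ apart lie in distinct blocks, and $\gamma$ is active for at least one of any two of these blocks. So it suffices to fix $\Sigma$, with base vertex $\sigma$, and show that $O(\sqrt L(\log N)^2|S|)$ elements are active for $\Sigma$. Let $P_r$ be the set $P(\sigma)$ of the ordering at scale $r$. For $\gamma,s,s'$ as above, the first third of $\gamma[s,s']$ lies within $\eta r$ of $P_r$.

\medskip\noindent{\bf Step 3: marked pairs.}
Put $\eta_4=\eta$. For $j=3,2,1,0$, let $\eta_j\le\eta_{j+1}$ be at most the tolerance $\eps$ that Proposition~\ref{prop:extreme} gives for $\eta_{j+1}$. For $r>J$, let $U_0=S^i_r$, where $i$ is maximal with $2^{i+1}\le\eta_0r$. Given $U_j$, take an $(r,\eta_{j+1})$-ordering of it, {\it mark} all pairs $(x,y)$ with $x\in U_j$ and $y\in P(x)$, and let $U_{j+1}$ be the union of $U_j$ and the sets $P(x)$. Doing this for $j=0,\dots,3$ marks $O(|S^i_r|)$ pairs. By \eqref{eq:telescope}, the total over all $r$ is $O(|S|)$.

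We claim that if $s,s'\in S$ are at scale $r$, then the first third of $[s,s']$ contains two vertices, at least $r/21$ apart, that are within $\eta r$ of the two points of a marked pair. Let $u_j\in[s,s']$ be at distance $(2/3)^jd(s,s')$ from $s$. Suppose that $s$ and $u_j$ are within $\eta_jr$ of points of $U_j$, which is true for $j=0$. If the point near $s$ comes first, then $s$ and the point one third of the way to $u_j$ are as claimed. Otherwise $(u_j,u_{j+1})$ is within $\eta_{j+1}r$ of a marked pair, and we continue with $j+1$. If the second case occurs for $j=3$, then $u_3$ and $u_4$ are as claimed.

\medskip\noindent{\bf Step 4: classes.}
By Steps 2 and 3, an $r$-active element carries a marked pair to within $2\eta r$ of a pair $p,p'\in P_r$ with $d(p,p')\ge r/25$. Partition the $r$-active elements into {\it classes} according to these two pairs. There are $O(|S|)$ classes in all.

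If $\gamma,\gamma'$ are in one class, then $g=\gamma\gamma'^{-1}$ moves $p$ and $p'$ by at most $4\eta r$. By Lemma~\ref{lem:margulis}(2), $g$ lies in a cyclic group $\Xi$ that depends only on $(p,p')$. Thus $O(1)$ groups $\Xi$ occur for each $r$. One of $p,p'$ is at least $r/50$ from $\sigma$, so if $g\ne1$ then Lemma~\ref{lem:margulis}(1) gives
\begin{equation}\label{eq:range}
\frac r{200N}\le d(\sigma,g\sigma)\le r.
\end{equation}

For each active $\gamma$, fix $s(\gamma)\in S$ with $w(\gamma):=\gamma s(\gamma)\in\Sigma$. With $g$ as above, $\gamma$ carries $[s(\gamma),s(\gamma')]$ to a geodesic from $w(\gamma)$ to $gw(\gamma')$.

Identify a large ball about $\sigma$ with a ball in $T$. The elements of $\Xi$ that move $\sigma$ by at most $J$ lift to commuting elements of $F$, and so to powers $a^j$ of one element $a$. Call those with $|j|\le\sqrt L+K$ {\it small}. Suppose $g=a^j$ moves $\sigma$ by at most $J$ and is not small. The projection of $\Sigma$ to the axis of $a$ is shorter than $K$ periods. So for $w,w'\in\Sigma$, the geodesic $[w,gw']$ runs from $w$ to the axis and then follows the axis for length at least $\sqrt L$. We conclude:
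\begin{itemize}
\item[$(\dagger)$] The geodesic $[w,gw']$ has length at least $\sqrt L$. Its initial segment of length $\sqrt L/20$ runs along $\Sigma$, unless $w$ is within $\sqrt L/20$ of one of at most two vertices determined by $\Sigma$ and $\Xi$.
\end{itemize}
These vertices are the ends of the intersection of $\Sigma$ with the axis, or the point of $\Sigma$ nearest to the axis.

\medskip\noindent{\bf Step 5: the sizes of the classes.}
For each scale $\rho$, let $i=0$ if $\rho<N^3$, and otherwise let $i$ be maximal with $2^i\le\rho/N^3$. Take a $(\rho,\eta)$-ordering of $S^i_\rho$. Say that $\gamma$ is {\it charged to $(\rho,x)$} if its class contains an element $\gamma'$ such that $g=\gamma\gamma'^{-1}$ is not small, the points $s(\gamma),s(\gamma')$ are at scale $\rho$, and the approximation $x$ of $s(\gamma)$ precedes that of $s(\gamma')$. Two uncharged elements of a class differ by a small element. So there are $O(\sqrt L|S|)$ uncharged elements in all.

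We claim that, for fixed $\Xi$, $\rho$ and $x$, only $O(\sqrt L)$ elements are charged. For each of them, the vertex at distance $\rho/6$ along $[s(\gamma),s(\gamma')]$ is within $\eta\rho$ of $P(x)$. There are two cases.

Suppose $d(\sigma,g\sigma)\le J$. Then $s(\gamma)=x$, so $\gamma$ is determined by $w(\gamma)$. The graph is a tree at this scale, so the first $\rho/10$ letters of the geodesic take $O(1)$ values. By $(\dagger)$ and Lemma~\ref{lem:blocks}, there are $O(\sqrt L)$ possibilities for $w(\gamma)$.

Suppose $d(\sigma,g\sigma)>J$, so that $\rho\ge J/2$. Apply Proposition~\ref{prop:extreme} to the orbit $\Xi\sigma$ at scale $\rho$. By symmetry we may take $\sigma$ as the extreme point. Hence the vertex at distance $\rho/6$ along $\gamma[s(\gamma),s(\gamma')]$ is within $\eta\rho$ of one of $O(1)$ vertices. So the elements $\gamma$ fall into $O(1)$ families, in each of which they carry a fixed point of $P(x)$ to within $2\eta\rho$ of a fixed vertex $v$ with $d(\sigma,v)\ge\rho/7$. For $\gamma_1,\gamma_2$ in one family, $\gamma_1\gamma_2^{-1}$ moves $v$ by at most $4\eta\rho$ and $\sigma$ by at most $2L+4\rho/N^3$. If $\rho\ge N^3$, then $\gamma_1=\gamma_2$ by Lemma~\ref{lem:margulis}(1). If $\rho<N^3$, then by Lemma~\ref{lem:margulis}(2) the points $w(\gamma)=\gamma x$ lie in one orbit of a cyclic group, and the family has at most $K$ elements. This proves the claim.

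By \eqref{eq:range}, a given $\rho$ occurs with only $O(\log N)$ values of $r$, and hence with $O(\log N)$ groups $\Xi$. By \eqref{eq:telescope}, there are $O(|S|\log N)$ pairs $(\rho,x)$. So $O(\sqrt L(\log N)^2|S|)$ elements are charged, which completes the proof.
\end{proof}

\section{Cycles and cochains along the axis}\label{sec:key}

\subsection{The action}\label{sub:action}

Let $q$ be a prime with $qN\mid e$. All chains and cochains have finite support and coefficients in $\F_q$. Let $Z$ be the space of $1$-cycles of $X$, and let $Z^*$ be the space of functionals on $Z$ given by $1$-cochains. For $z\in Z$, let $|z|$ be the number of edges in its support. For $c\in Z^*$, let $|c|$ be the least size of the support of a representative. Put
\[
[c,z]=\#\{\gamma\in B: c(\gamma z)\ne0\}.
\]
Let $\be_i$ be the edge from $1$ to $x_i$, and let $c_i$ be the dual cochain. Since $B$ acts freely on edges,
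\begin{equation}\label{eq:pairing}
[c,z]\le|c|\,|z|,\qquad |z|=\sum_i[c_i,z].
\end{equation}

With $M=F^N$ we have $Z=M/M^q[M,M]$, and $F^e\le M^q$. So $\Aut(B(n,e))$ acts on $Z$. Explicitly, an automorphism $\alpha$ induces $\bar\alpha\in\Aut(B)$ and lifts to an endomorphism of $F$. The lift gives a map $X\to X$ that equals $\bar\alpha$ on vertices and takes edges to paths. The resulting $\bar\alpha$-equivariant chain map $P_\alpha$ restricts to the action on $Z$.

Each edge is crossed by the images of boundedly many edges. So $\Aut(B(n,e))$ also acts on $Z^*$, and $[\alpha c,\alpha z]=[c,z]$. The maps $\Phi^{\pm1}$ change $|z|$ and $|c|$ by bounded factors. Inner automorphisms act as translations by elements of $B$, and translating $c$ or $z$ does not change $|c|$, $|z|$ or $[c,z]$. No constant below depends on $q$ until $N$ is fixed.

\subsection{Detecting cochains with leaves}

If $Y\subset T$ is a subtree, we call the components of $T\setminus Y$ its {\it cones}. The {\it Whitehead graph} of $Y$ has the cones as vertices. Two cones are adjacent if a leaf of $\Lambda^+\cup\Lambda^-$ has an end in each.

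\begin{lemma}\label{lem:whitehead}
If $Y$ has at most two ends, then its Whitehead graph is connected.
\end{lemma}

\begin{proof}
Otherwise there is a nonconstant, locally constant function on $\p F\setminus\p Y$ that agrees at the two ends of each leaf on which it is defined. Remove from $\p F$ the finitely many points in the Cannon--Thurston fibers that meet $\p Y$. By (L4), the function descends to a nonconstant, locally constant function on a Menger curve minus at most two points. But that space is connected.
\end{proof}

A cochain $c$ on $T$ is {\it minimal} if its support cannot be made smaller by adding a coboundary. A {\it detector} for $c$ is a segment $\omega$ of a leaf such that $c(\omega)\ne0$ and every line containing $\omega$ has all its edges of $\supp c$ inside $\omega$.

\begin{lemma}\label{lem:detect}
There are $R$ and $\kappa_0>0$ such that every minimal cochain $c$ on $T$ has at least $\kappa_0|\supp c|$ detectors of length at most $R$.
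\end{lemma}

\begin{proof}
Write $c=\delta f$ for a function $f$ on the vertices, not necessarily of finite support. Minimality implies:
\begin{itemize}
\item[$(\ddagger)$] If $f$ takes the same value at more than $n$ neighbors of $v$, then it takes that value at $v$.
\end{itemize}
Suppose a leaf has its ends in two disjoint cones on whose vertices $f$ is constant, with different values. Then the segment between the first vertices of these cones is a detector.

Lemma~\ref{lem:whitehead} gives constants $R_0$ and $R_1$ as follows. They are uniform because the spaces of horoballs and of lines through a given vertex are compact.
\begin{enumerate}[(i)]
\item If $v$ is on the boundary of a horoball in $T$, then the $2n-1$ cones attached at $v$ are connected in the Whitehead graph of the horoball through cones attached within $R_0-2$ of $v$.
\item If $v$ is on a line, then the cones of the $R_0$-neighborhood of the line that project within $1$ of $v$ are connected through cones that project within $R_1$ of $v$.
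\end{enumerate}

Root $T$ at a vertex more than $R_0$ away from $\supp c$. Let $Y$ be the convex hull of the root and $\supp c$. Let $Y'$ be the subtree of vertices that have a descendant in $Y$ exactly $R_0$ levels below.

Suppose $u\in Y'$ has no child in $Y'$. Let $v$ be the parent of a lowest descendant of $u$ in $Y$, and apply (i) to a horoball centered at an end beyond $u$. The function $f$ is constant on each cone involved. It does not take a single value on the children of $v$, by $(\ddagger)$, since one of the edges to them is in $\supp c$. So there is a detector of bounded length below $u$. Distinct such $u$ give distinct detectors. Hence the number of {\it special} vertices of $Y'$, meaning the root, the childless vertices and the branch vertices, is at most twice the number of detectors.

Suppose next that $v\in Y'$ is more than $R_1+2$ from every special vertex. Near $v$ the tree $Y'$ is a segment. Extend it to a line and apply (ii). Again $f$ is constant on each cone involved. If these cones yield no detector, then $f$ has a single value on the cones that project within $1$ of $v$. Working inward by $(\ddagger)$, and using $2n-2>n$, we see that $f$ has this value on all vertices that project within $1$ of $v$. Then no edge of $\supp c$ is incident to $v$ or projects to $v$.

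Every edge of $\supp c$ is within $R_0$ of $Y'$. So it is at bounded distance from a special vertex or from a detector of bounded length. The lemma follows.
\end{proof}

From now on put $L=(\log N)^5$. Given $\eps>0$, call a cycle $z\neq0$ {\it $\pm$-long} if all but $\eps|z|$ edges of its support are covered by edge-disjoint paths of length $L$ in the support that are labeled by $\pm$-words.

\begin{prop}\label{prop:sign}
There are $\eps,\kappa>0$ such that the following holds for large $N$. Every $c\in Z^*$ can be given a {\em sign} $\pm$ such that $[c,z]\ge\kappa|c|\,|z|$ for all $\pm$-long cycles $z$.
\end{prop}

\begin{proof}
Choose a representative of $c$ with least support. Apply Lemma~\ref{lem:partition} with $J=C_1L$ and $H=(2J+2)/\eps$. This writes $c=c^0+c^1+c^2+\cdots$, where $c^0$ has at most $\eps|c|$ edges. Each {\it piece} $c^i$ with $i\ge1$ lies in a ball that is a tree, and we lift it to $T$. The lift is minimal, since an improvement would project to an improvement of $c$. By Lemma~\ref{lem:detect}, the pieces have at least $\kappa_0|c|/4$ detectors in total that come from one lamination, say $\Lambda^+$. Give $c$ the sign $+$.

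Let $z$ be $+$-long. Discard those of its paths that contain a vertex that is not $10H$-plain in $\supp z$. By Lemma~\ref{lem:plain}, the remaining $m$ paths cover all but $2\eps|z|$ edges. Let $W$ be the union of their vertex sets. By (L2), each path contains at least $L/(2R')$ translates of each detector.

Call $(\gamma,i)$ a {\it hit} if $\gamma$ carries a detector $\omega$ of $c^i$ into one of these paths. Near $\gamma\supp c^i$, the cycle $z$ is then a nonzero multiple of a geodesic through $\gamma\omega$. So $(\gamma c^i)(z)\neq0$. Any other detector giving the same hit shares an edge with $\omega$, so there are boundedly many. Thus there are at least $\kappa_1|c|\,|z|$ hits, where $\kappa_1>0$ does not depend on $N$ or on $\eps\le1/4$.

Let $S$ be the set of endpoints of the edges of $\supp c$. If $\gamma$ makes $t\ge2$ pieces meet $W$, then $\sep_J(W\cap\gamma S)\ge t$. By Theorem~\ref{thm:far}, the number of hits with such $\gamma$ is at most
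\[
4C_2\,\frac{|z|}L\,\sqrt L\,(\log N)^2|c|=o(|c|\,|z|).
\]
The remaining hits have distinct $\gamma$. Each has $(\gamma c)(z)\ne0$, unless $\gamma$ carries an edge of $\supp c^0$ into $\supp z$, or an edge of $\supp c$ to an uncovered edge of $\supp z$. These exceptions account for at most $3\eps|c|\,|z|$ elements. Taking $\eps=\min\{\kappa_1/10,1/4\}$ and $\kappa=\kappa_1/2$ finishes the proof.
\end{proof}

We fix this value of $\eps$ in the definition of long cycles.

\subsection{Flaring}

A sequence $(a_k)_{k\in\Z}$ of positive integers {\it flares} if the ratios of consecutive terms are bounded and there is $j$ with $\max\{a_{k-j},a_{k+j}\}\ge2a_k$ for all $k$. Once such a sequence fails to decrease over a step of length $j$, it doubles at each further step in that direction. So it has a least minimizer $\tau$, and
\begin{equation}\label{eq:flare}
a_k\ge C^{-1}2^{|k-l|/j}a_l\qquad\text{whenever $l$ lies between $\tau$ and $k$.}
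\end{equation}
For the same reason, $a_{k-j}\ge2a_k$ implies $k\le\tau+C$, and $a_{k+j}\ge2a_k$ implies $k\ge\tau-C$. Here $C$ depends only on $j$ and the bound on the ratios.

\begin{lemma}\label{lem:cycles}
For large $N$ and $0\ne z\in Z$, the sequence $|\Phi^kz|$ flares, with constants independent of $z$ and $N$. Let $\tau(z)$ be its least minimizer. There is $k_1=k_1(N)$ such that $\Phi^kz$ is $+$-long for $k\ge\tau(z)+k_1$ and $-$-long for $k\le\tau(z)-k_1$.
\end{lemma}

\begin{proof}
Take $j$ from (L1), and let $\Psi=\Phi^{\pm j}$. On the vertices of $X$ it is a bi-Lipschitz bijection, uniformly in $N$. Let $\ell$ be a large constant. By Lemma~\ref{lem:plain} and the girth bound, at least half of $\supp z$ is covered by edge-disjoint paths $p$ of length $\ell$ whose vertices are $\ell$-plain.

The image of the chain $p$ is the geodesic labeled $\Psi(w_p)$, where $w_p$ is the label of $p$. If the image of another edge of $\supp z$ meets this geodesic, then that edge is at bounded distance from $p$. By plainness it is at bounded distance from an end of $p$. So, apart from a bounded number $C$ of edges, the geodesic lies in $\supp\Psi z$ and is disjoint from the images of the other paths. Here $C$ does not depend on $\ell$. If $\ell\ge C$, then (L1) gives
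\[
|\Phi^jz|+|\Phi^{-j}z|\ge\frac{|z|}{2\ell}(10\ell-2C)\ge4|z|.
\]
This proves flaring.

Put $k_1=2j\log_2L=O(\log\log N)$. For $k\ge\tau(z)+k_1$, let $y=\Phi^kz$ and $y'=\Phi^{k-k_1}z$. By \eqref{eq:flare}, $|y'|=O(|y|/L^2)$. By (L3), $y$ is a linear combination of $O(k_1|y'|)$ paths labeled by $+$-words or letters. Their total length is at most $(\log N)^{O(1)}|y'|$, so their union has $b_1\le|y'|$ by Corollary~\ref{cor:sparse}. Cutting the union at its branch vertices and at the ends of the paths gives $O(k_1|y'|)$ arcs. Each arc lies in one of the paths, and $y$ is constant along it. Cutting the arcs of $\supp y$ into paths of length $L$ leaves $O(k_1L|y'|)=o(|y|)$ edges uncovered. So $y$ is $+$-long. The other case is symmetric.
\end{proof}

We now fix $N$ large enough for all of the above, together with $q$. From here on, constants may depend on them.

\begin{prop}\label{prop:key}
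For $0\ne c\in Z^*$, the sequence $|\Phi^kc|$ flares, with constants independent of $c$. Let $\tau(c)$ be its least minimizer. There is $C$ such that, if $z\neq0$ and $k$ lies between $\tau(c)$ and $\tau(z)$ at distance at least $C$ from both, then
\[
\kappa\,|\Phi^kc|\,|\Phi^kz|\le[c,z]\le|\Phi^kc|\,|\Phi^kz|.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:cycles}, for some $j$ there are $\pm$-long cycles $z^\pm$ with $|\Phi^{\mp j}z^\pm|\le\kappa|z^\pm|/2$. If $c$ has sign $\pm$, then
\[
|\Phi^{\mp j}c|\,|\Phi^{\mp j}z^\pm|\ge[c,z^\pm]\ge\kappa|c|\,|z^\pm|,
\]
so $|\Phi^{\mp j}c|\ge2|c|$. Applied to each $\Phi^kc$, this proves flaring. It also shows that $\Phi^kc$ has sign $+$ for $k\le\tau(c)-C$ and sign $-$ for $k\ge\tau(c)+C$.

If $\tau(z)+C\le k\le\tau(c)-C$, then $\Phi^kz$ is $+$-long and $\Phi^kc$ has sign $+$. In the opposite order, both signs are $-$. Since $[c,z]=[\Phi^kc,\Phi^kz]$, the inequalities follow from Proposition~\ref{prop:sign} and \eqref{eq:pairing}.
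\end{proof}

\section{A projection complex built from cycles}\label{sec:proj}

Let $\Gamma$ be the image of $\Aut(B(n,e))$ in $\mathrm{GL}(Z)$, modulo translations. It is a quotient of $\Out(B(n,e))$. We write $\phi$ also for its image in $\Gamma$, which has infinite order by Lemma~\ref{lem:cycles}.

\subsection{A distance function}

Fix a $+$-long cycle $z^+$ and a $-$-long cycle $z^-$. For $g,h\in\Gamma$, define
\[
\bd(g,h)=\log\sum_{i,\pm}[hc_i,gz^\pm],\qquad \pi(g)=-\tau(gz^+).
\]
The function $\bd$ is left-invariant, but need not be symmetric. We write $\approx$ and $\lesssim$ for relations that hold up to a uniform additive error. By \eqref{eq:pairing} and Proposition~\ref{prop:sign},
\begin{equation}\label{eq:dist}
0\le\bd(g,h)=\log\sum_\pm|h^{-1}gz^\pm|\approx\log\sum_i|g^{-1}hc_i|.
\end{equation}

\begin{lemma}
There is a constant $C$ such that the following hold for all $g,h,o\in\Gamma$.
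\begin{enumerate}[(D1)]
\item $\bd(g,h)\lesssim\bd(g,o)+\bd(o,h)$.
\item $\pi(\phi g)=\pi(g)+1$, and for each $u\in\Gamma$ the difference $\pi(gu)-\pi(g)$ is bounded independently of $g$.
\item $\bd(g,\phi^{\pi(g)})+|k-\pi(g)|/C\lesssim\bd(g,\phi^k)$, and the same holds with the arguments of $\bd$ reversed.
\item If $|\pi(g)-\pi(h)|\ge C$ and $k$ lies between $\pi(g)$ and $\pi(h)$, then $\bd(g,h)\approx\bd(g,\phi^k)+\bd(\phi^k,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (D1) follows from $[hc_i,gz^\pm]\le|o^{-1}hc_i|\,|o^{-1}gz^\pm|$. By Proposition~\ref{prop:key} and \eqref{eq:flare}, $|\tau(c)-\tau(z)|$ is bounded in terms of $[c,z]$. The numbers $[gc_i,guz^\pm]$ do not depend on $g$. This gives (D2), and it shows that all the numbers $-\tau(gc_i)$ and $-\tau(gz^\pm)$ are at bounded distance from $\pi(g)$. Then (D3) follows from \eqref{eq:flare} and \eqref{eq:dist}. For (D4), move $k$ a bounded amount away from $\pi(g)$ and $\pi(h)$, and apply Proposition~\ref{prop:key} to each term of the sum.
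\end{proof}

\subsection{A finiteness lemma}

Balls for $\bd$ may be infinite, because a cycle of bounded size can have components that are far apart. The next lemma takes the place of properness.

\begin{lemma}\label{lem:wpd}
For every $A$ there is $b_0$ such that, for all integers $a,b$ with $|b|\ge b_0$, only finitely many $h\in\Gamma$ satisfy $\bd(h,1)\le A$ and $\bd(\phi^{-b}h\phi^a,1)\le A$.
\end{lemma}

\begin{proof}
Suppose $\bd(h,1)\le A$, and let $\alpha\in\Aut(B(n,e))$ represent $h$. By \eqref{eq:dist}, the functionals $c_i\circ\alpha$ have representatives $c_i'$ with at most $A'$ edges in total, where $A'$ depends only on $A$. Let $P$ be the $\bar\alpha$-equivariant map on $1$-chains with $c_i\circ P=c_i'$. It agrees with $\alpha$ on $Z$, and the chains $P\be_i$ have at most $A'$ edges in total.

The infinite torsion group $B$ has one end. So $c_i'-c_i\circ P_\alpha$, which vanishes on cycles, is the coboundary of a finitely supported function. Therefore $P=P_\alpha+\beta\p$ for an $\bar\alpha$-equivariant map $\beta$ from $0$-chains to $1$-chains, and
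\[
\p P\be_i=(\bar\alpha(x_i)-1)\,\xi,\qquad\text{where }\xi=1+\p\beta(1)\in\F_q[B].
\]
The coefficients of $\xi$ sum to $1$. By Corollary~\ref{cor:sparse}, at least $|U|$ edges leave any finite set $U$ of vertices. Applying this to the set of inverses of the elements of $\supp\bar\alpha^{-1}(\xi)$ shows that $|\supp\xi|\le2A'$.

Now suppose there is an infinite sequence of distinct elements $h$ as in the statement. Pass to the ultrapowers $B^*\supset B$ and $X^*\supset X$. The components of $X^*$ are indexed by $\Omega=B^*/B$. Since centralizers of nontrivial elements of $B$ are finite, distinct points of $\Omega$ have trivial common stabilizer in $B^*$. The supports above have bounded size. So we obtain an injective homomorphism $\bar\alpha\colon B\to B^*$, an equivariant map $P$ from chains of $X$ to finite chains of $X^*$, and an element $\xi\in\F_q[B^*]$.

The image of $\xi$ in $\F_q[\Omega]$ is nonzero. It is $\bar\alpha(B)$-invariant, because each $(\bar\alpha(x_i)-1)\xi$ is a boundary. So $\bar\alpha(B)$ has a finite orbit in $\Omega$. As $B$ is infinite, this orbit is a fixed point and all other orbits are free. After composing with translations we may assume that $\bar\alpha(B)\le B$. Then $\bar\alpha$ is the same for almost all terms of the sequence.

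Let $P_0$ be the part of $P$ with values in $X$. Let $g_1B,\dots,g_sB$ represent the other orbits that occur in the chains $P\be_i$, and let $g_tQ_t$ be the part of $P$ with values in $g_tX$. Since these orbits are free, $Q_t$ is a linear map on chains of $X$ with at most $A'$ nonzero matrix entries, and
\begin{equation}\label{eq:floating}
P(y)=P_0(y)+\sum_t\sum_{\gamma\in B}\bar\alpha(\gamma)\,g_t\,Q_t(\gamma^{-1}y).
\end{equation}
In particular, the image of a cycle has at most $A'$ edges in each component other than $X$.

Suppose that $y=Q_tz\ne0$ for some $z\in Z$. Then $y$ is a cycle with $|y|\le A'$. The preceding analysis also applies to the sequence $\Phi^{-b}\alpha\Phi^a$. This sequence takes $\Phi^{-a}z$ to a cycle whose part in some component other than $X$ is a translate of $\Phi^{-b}y$. So $|\Phi^{-b}y|\le A'$. By \eqref{eq:flare}, this is impossible when $|b|$ exceeds a constant depending on $A'$.

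Thus every $Q_t$ vanishes on $Z$. Formula \eqref{eq:floating} is determined by its values on the edges $\be_i$, so it holds for almost all terms of the sequence. These terms all act on $Z$ as $P_0$, although they were distinct in $\Gamma$. This contradiction proves the lemma.
\end{proof}

\subsection{Verification of the projection axioms}

Let $E$ be the group of all $h\in\Gamma$ such that $h\phi^sh^{-1}=\phi^t$ for some nonzero integers $s,t$.

\begin{lemma}\label{lem:P1}
The subgroup $\la\phi\ra$ has finite index in $E$. The sets $\pi(h\la\phi\ra)$ with $h\notin E$ have uniformly bounded diameter.
\end{lemma}

\begin{proof}
Put $m_i=h\phi^i$ and $k_i=\pi(m_i)$, and suppose that $|k_a-k_b|$ is very large for some $a<b$. By (D2), there is a very long interval $I\subset(a,b)$ on which $k_i$ lies between $k_a$ and $k_b$, far from both. Let $i\in I$ and $o=\phi^{k_i}$. Applying (D4) twice to $\la\phi\ra$ and once to its translate $h\la\phi\ra$, and then applying (D1), we get
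\begin{align*}
\bd(m_a,o)+\bd(o,m_i)+\bd(m_i,o)+\bd(o,m_b)&\approx\bd(m_a,m_i)+\bd(m_i,m_b)\\
&\approx\bd(m_a,m_b)\lesssim\bd(m_a,o)+\bd(o,m_b).
\end{align*}
So $h_i=\phi^{-k_i}h\phi^i$ satisfies $\bd(h_i,1),\bd(1,h_i)\le A$ for a uniform constant $A$. Let $b_0$ be given by Lemma~\ref{lem:wpd}.

For $i,i+l\in I$, property (D1) gives $\bd(1,\phi^l)\lesssim\bd(1,\phi^{k_{i+l}-k_i})$. By (D3), we can fix $l$ so that $|k_{i+l}-k_i|\ge b_0$. By (D2), this difference takes only finitely many values. Lemma~\ref{lem:wpd} now places these $h_i$ in a finite set $\mathcal F$ that does not depend on $h$. If $I$ is long enough, then $h_i=h_{i'}$ for some $i\ne i'$, and so $h\in E$. This proves the second statement.

If $h\in E$, then $\pi(h\la\phi\ra)$ is unbounded by (D2), so $h\in\la\phi\ra\mathcal F\la\phi\ra$. Each double coset of $\la\phi\ra$ in $E$ is a finite union of cosets. This proves the first statement.
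\end{proof}

For $Y\in\Gamma/E$ and $g\in\Gamma$, define
\[
\pi_Y(g)=\{u\phi^{\pi(u^{-1}g)}:u\in Y\},\qquad\pi_Y(Y')=\bigcup_{g\in Y'}\pi_Y(g).
\]
These sets are equivariant. By (D1), (D3) and Lemma~\ref{lem:P1}, each point of $\pi_Y(g)$ coarsely minimizes both $\bd(g,\cdot)$ and $\bd(\cdot,g)$ on $Y$, and these functions grow linearly away from it. So $\pi_Y(g)$ has uniformly bounded diameter. We use the notation $d_Y$ for elements as well as for cosets.

\begin{prop}\label{prop:axioms}
The projections $\pi_Y$ satisfy (P1), (P2) and (P3).
\end{prop}

\begin{proof}
Axiom (P1) follows from Lemma~\ref{lem:P1} and (D2).

For (P2), suppose that $Y\ne Y'$ and that $d_Y(Y',g)$ is large for some $g\in\Gamma$. Choose $o\in\pi_Y(Y')$. By (D4) and (P1),
\[
\bd(y,g)\approx\bd(y,o)+\bd(o,g)\qquad\text{for all }y\in Y'.
\]
So $\bd(\cdot,g)$ and $\bd(\cdot,o)$ have the same coarse minimizers on $Y'$. As $o\in Y$, we conclude that there is $\theta$ such that
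\begin{equation}\label{eq:behrstock}
d_Y(Y',g)>\theta\quad\Longrightarrow\quad d_{Y'}(Y,g)\le\theta.
\end{equation}
Together with (P1), this gives (P2) for a larger constant.

For (P3), fix $g,h\in\Gamma$ and a constant $\theta'$ much larger than $\theta$. For each $Y$ with $d_Y(g,h)>\theta'$, choose $o_Y\in Y$ halfway between $\pi_Y(g)$ and $\pi_Y(h)$. By (D4), $0\le\bd(g,o_Y)\lesssim\bd(g,h)$. If $Y\neq Y'$ are two such cosets, then by \eqref{eq:behrstock} we may name them so that $d_Y(Y',h)\le\theta$. By (D4),
\[
\bd(g,o_{Y'})\approx\bd(g,o_Y)+\bd(o_Y,o_{Y'}),
\]
and by (D3) the last term is large when $\theta'$ is. So the numbers $\bd(g,o_Y)$ are at least $1$ apart and lie in a bounded interval. There are therefore finitely many such $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N_0$ be large enough for the results of Sections~\ref{sec:burnside}--\ref{sec:key}. Given $e$ with a proper odd divisor $N\ge N_0$, choose a prime $q$ dividing $e/N$, and let $\Gamma$ be as above. By Proposition~\ref{prop:axioms} and Theorem~\ref{thm:BBF}, the group $\Gamma$ acts on a quasi-tree with $\phi$ loxodromic and WPD.

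For $n\ge3$, the group $\Out(F_n)$ has a perfect subgroup of index two. So it maps onto neither $\Z$ nor the infinite dihedral group. Its image in $\Gamma$ is infinite, and hence is not virtually cyclic. By Theorem~\ref{thm:BBF}, both this image and $\Gamma$ are acylindrically hyperbolic.
\end{proof}

\end{document}
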